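\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\q}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ik}{\operatorname{Ik}}
\newcommand{\Ind}{\operatorname{Ind}}

\title[Ikeda type lifts and cohomology]{Ikeda type lifts and the low degree cohomology of arithmetic groups of type $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the low degree cohomology of arithmetic manifolds of type $E_7$, compact or not, comes from $GL_2$. For quotients of the exceptional tube domain, the first non-invariant classes occur in degree $11$. We compute $H^{11}$ as a Hecke module: it consists exactly of the Ikeda type lifts of Hilbert cusp forms of parallel weight $10$. Up to degree $15$, every non-invariant eigenclass is lifted from weight $10$ or weight $18$. These results follow from a classification, for every form of $E_7$ over every number field, of the discrete automorphic representations with a real component $A_\q(\lambda)$ whose Levi subgroup is non-compact of type $E_6$ or $D_6$.
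\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\mathfrak T\subset\C^{27}$ be the exceptional tube domain. Following Ikeda \cite{Ik}, Kim and Yamauchi \cite{KY1,KY2} lifted elliptic cusp forms of weight $k$ to cusp forms of weight $k+8$ on $\mathfrak T$. These lifts are very far from tempered. Arthur's conjectures \cite{A1} predict a converse: a cohomological representation which is this far from tempered at one real place is a character or such a lift. A converse of this kind is what one needs in order to compute cohomology.

For classical groups, theorems of this type are due to Gelbart and Rogawski \cite{GR} for $H^1$ of Picard surfaces, to Weissauer \cite{We} for $H^2$ of Siegel threefolds, and to Bergeron, Millson and M{\oe}glin \cite{BMM} for orthogonal and unitary groups. The last work rests on the endoscopic classification. No such classification is known for $E_7$, and on a compact quotient there are no Fourier expansions either. The earlier general result that we know for $E_7$ is the vanishing theorem of Vogan and Zuckerman \cite{VZ}. Here we determine what happens in the first degrees where it no longer applies.

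To state the results, let $F$ be a number field with adele ring $\A$. Let $G'=(\mathbb G_m\times G^{\rm sc})/\mu_2$, where $G^{\rm sc}$ is any simply connected $F$-group of type $E_7$, and let $G$ be the split form of $G'$. A \emph{discrete representation} of $G'(\A)$ is an irreducible summand of $L^2(G'(F)\R_{>0}\backslash G'(\A))$. Number the simple roots $\beta_i$ and the fundamental weights $\omega_i$ as in Bourbaki, and put
$$\theta_0=\{\beta_2,\beta_5,\beta_7\},\qquad h=\beta_2+\beta_5+\beta_7,\qquad \Lambda=\omega_1+\omega_3+\omega_4+\omega_6 .$$
Let $R\subset G$ be the parabolic subgroup whose Levi subgroup has simple roots $\theta_0$. For a unitary cuspidal representation $\tau$ of $GL_2(\A)$, trivial on $\R_{>0}$, let $\Ik(\tau)=\otimes_u\Ik(\tau_u)$, where $\Ik(\tau_u)$ is the Langlands quotient of $\Ind_R^G((\tau_u\boxtimes\tau_u\boxtimes\tau_u)\otimes\Lambda)$; see Section \ref{residue}. We call $\pi$ an \emph{Ikeda type lift} of $\tau$ if $\pi_w\simeq\Ik(\tau_w)$ for almost all $w$. These local components belong to the degenerate principal series used in \cite{KY1,KY2}.

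A second lift will occur. For a root $\beta$, let $\rho_\beta$ be half the sum of the positive roots orthogonal to $\beta$; these span a system of type $D_6$. Let $\chi$ be a unitary Hecke character and $\tau$ a cuspidal representation of $PGL_2(\A)$ with Satake parameters $\{y_w,y_w^{-1}\}$. We call $\pi$ a \emph{Heisenberg lift} of $(\chi,\tau)$ if its Satake parameter is $\chi(\varpi_w)\,y_w^{\beta}\,q_w^{\rho_\beta}$ for almost all $w$, the first factor being central.

Suppose that $F$ is totally real and that $G^{\rm sc}(F_v)$ is non-compact for exactly one real place $v$. Let $K_\infty$ be the identity component of the product of the center of $G'(F\otimes\R)$ and a maximal compact subgroup. Put
$$X_K=G'(F)\backslash G'(\A)/K_\infty K,\qquad H^j=\varinjlim_K H^j_{(2)}(X_K,\C)=H^j_{\rm inv}\oplus H^j_0 .$$
Here $H^j_{\rm inv}$ is spanned by the invariant differential forms on the connected components, and $H_0^j$ is its orthogonal complement. Define $r,r',d$ by the table
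$$\begin{array}{c|cccc}
G^{\rm sc}(F_v)&\dim_\R X_K&r&r'&d\\ \hline
E_{7(-25)}&54&11&15&2\\
E_{7(-5)}&64&12&18&1\\
E_{7(7)}&70&15&21&2
\end{array}$$
By \cite{VZ}, $H^j_0=0$ for $j<r$.

\begin{theorem}\label{main1}
\begin{enumerate}
\item As representations of $G'(\A_f)$,
$$H_0^r\simeq\bigoplus_\tau\Ik'(\tau_f)^{\oplus d}\ne0,$$
where $\tau$ runs over the cuspidal representations of $GL_2(\A)$ of parallel weight $10$. Here $\Ik'(\tau_f)=\otimes_{w<\infty}\Ik(\tau_w)$ if $G'$ is split at all finite places. In general it is the transfer of this representation given by Theorem \ref{main3}.
\item For $j\le r'$, every irreducible constituent of $H^j_0$ is an Ikeda type lift of a form of parallel weight $10$, or a Heisenberg lift of a form of parallel weight $18$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For the quotients of $\mathfrak T$, that is, for $E_{7(-25)}$, Theorem \ref{main1} holds for ordinary cohomology. Weight $10$ accounts for the odd degrees and weight $18$ for the even degrees. The two copies of $\Ik'(\tau_f)$ in $H^{11}$ have Hodge types $(10,1)$ and $(1,10)$.
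\end{corollary}

By Margulis arithmeticity and the congruence subgroup property for $E_7$ \cite{PR}, every finite volume quotient of $\mathfrak T$ is covered by a component of some $X_K$. Thus the corollary applies to all lattices. For example, Baily's modular group has $H^{11}=0$ because $S_{10}(SL_2(\Z))=0$. The newform of weight $10$ and level $2$, lifted to weight $18$ in \cite{KY2}, also produces classes of degree $11$ on a congruence cover.

Now let $F$ and $G'$ be arbitrary. We say that a unitary representation of $G'(\R)$ is \emph{of type $E_6$} (resp.\ \emph{of type $D_6$}) if its infinitesimal character is regular and integral, and it contains a module $A_\q(\lambda)$ whose Levi subalgebra has as derived algebra a non-compact form of $E_6$ (resp.\ $D_6$). For a real place $u$, let $\pm s_u$ be the infinitesimal character of $\tau_u$ on $\mathfrak{sl}_2$, so that $s_u=(k-1)/2$ in weight $k$.

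\begin{theorem}\label{main2}
Let $\pi$ be a discrete representation of $G'(\A)$ and $v$ a real place.
\begin{enumerate}
\item If $\pi_v$ is of type $E_6$, then $\pi$ is an Ikeda type lift of some $\tau$, and $\tau_v$ is a discrete series of weight at least $10$.
\item If $\pi_v$ is of type $D_6$, then $\pi$ is a Heisenberg lift of some $(\chi,\tau)$, and $\tau_v$ is a discrete series of weight at least $18$.
\end{enumerate}
At every real place $u$, the infinitesimal character of $\pi_u$ on the derived algebra is $\Lambda+s_uh$ in case (1), and $\rho_\beta+s_u\beta$ in case (2).
\end{theorem}

For the first lift we also obtain all multiplicities. Let $L^2_\tau(G')$ be the sum of the discrete representations which are Ikeda type lifts of $\tau$ and have the infinitesimal character of $\Ik(\tau)$.

\begin{theorem}\label{main3}
Assume that $\tau_v$ is a discrete series of weight at least $10$ at some real place $v$. Then the character $\Theta_u$ of $\Ik(\tau_u)$ is stable for every $u$. Define $\Theta'_u(\gamma')=\varepsilon(G'_u)\Theta_u(\gamma)$, where $\gamma'$ and $\gamma$ are matching strongly regular elements and $\varepsilon(G'_u)$ is the Kottwitz sign. Then $L^2_\tau(G')$ has character $\prod_u\Theta'_u$. Moreover:
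\begin{enumerate}
\item if $u$ is real and $\tau_u$ is a discrete series of weight at least $10$, then $\Theta_u'$ is the sum of the characters in the Adams--Johnson packet with Levi subgroup of type $E_6$;
\item if $u$ is finite and $\tau_u$ is square integrable, then $\Theta'_u\ne0$.
\end{enumerate}
\end{theorem}

The proofs have two steps. First we move $\pi$ to the split group by the stable trace formula. The Langlands exponent of $\pi_v$ is so large that at most one endoscopic group can interfere, and that group produces a Heisenberg lift. The idea of following exponents through the stabilization is taken from \cite{BC,BMM}. Second, on the split group the representation is too small to be cuspidal, and we recover $\tau$ from its constant terms. The parabolic subgroup $R$ was suggested by the last section of \cite{KY2}, where the lift is viewed as a CAP representation relative to the split form.

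\begin{remark}
We use the stabilization of the trace formula and, for the Heisenberg lifts, Arthur's classification for split $SO_8$. The last ingredients of these two results are supplied by the preprints \cite{H,AGIKMS}. We do not determine the multiplicities of the Heisenberg lifts, or the Galois action on $H^{11}$.
\end{remark}

Section 2 fixes notation. In Section 3 we use degenerate Whittaker models to restrict Satake parameters and cuspidal supports. Section 4 contains the classification on the split group, and Section 5 the comparison of trace formulas. The main theorems are proved in Section 6. In Section 7 we compute the standard $L$-functions.

\section{Preliminaries}

\subsection{Roots and Levi subgroups}
Let $\Phi$ be the root system and $W$ its Weyl group. We normalize $(\alpha,\alpha)=2$ and identify roots with coroots. Both $G$ and $\hat G=(\C^\times\times E_7^{\rm sc}(\C))/\mu_2$ have connected center and simply connected derived group. For $y\in\C^\times$ and $\beta\in\Z\Phi$, the element $y^\beta\in\hat T$ is the value of $\beta$ at $y$. We define $q^x$ similarly for $q>0$ and $x\in\R\Phi$.

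For a subsystem $\Psi\subset\Phi$, the square norm of the half sum $\rho_\Psi$ of positive roots is given by
\begin{equation}\label{norms}
\begin{array}{c|cccccc}
\Psi&E_7&E_6&D_6+A_1&D_6&A_7&\text{any other}\\ \hline
\|\rho_\Psi\|^2&399/2&78&111/2&55&42&<31
\end{array}
\end{equation}
This follows from the strange formula of Freudenthal and de Vries. Put $\rho=\rho_\Phi$. Every regular integral weight has norm at least $\|\rho\|$.

The roots orthogonal to $h$ form a system of type $E_6$ with basis
$$\beta_1,\ \beta_3,\ \beta_2+\beta_4,\ \beta_4+\beta_5,\ \beta_5+\beta_6,\ \beta_6+\beta_7 .$$
The weight $\Lambda$ is orthogonal to $\theta_0$ and takes the value $1$ on this basis, so it is the half sum of positive roots of this $E_6$. Hence
\begin{equation}\label{casimir}
(\Lambda+sh,\Lambda+sh)=78+6s^2,\qquad(\rho_\beta+s\beta,\rho_\beta+s\beta)=55+2s^2 .
\end{equation}
On the roots $\alpha$ with $(\alpha,h)=2$, the values of $\Lambda$ are the integers in $[-8,8]$. On the roots with $(\alpha,\beta)=1$, the values of $\rho_\beta$ are the elements of $\frac12+\Z$ in $[-\frac{15}2,\frac{15}2]$. So $\Lambda+sh$ is regular and integral if and only if $2s\in\Z$ and $|2s|\ge9$. For $\rho_\beta+s\beta$ the condition is that $2s$ is odd and $|2s|\geq17$. A generic unitary representation of $GL_2(\R)$ with $2s\in\Z_{>0}$ is a discrete series of weight $2s+1$.

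For a set $\theta$ of simple roots, let $P_\theta=M_\theta N_\theta$ be the standard parabolic subgroup of $G$, and let $r_\theta$ be the normalized Jacquet functor. The Siegel parabolic subgroup omits $\beta_7$. Its radical $N$ is identified with the split exceptional Jordan algebra $\mathfrak J$. The Heisenberg parabolic subgroup $Q$ omits $\beta_1$.

Suppose that all components of $\theta$ are of type $A$. As the center of $G$ is connected, the maps $SL_{n_i}\to M_\theta$ extend to a surjection
\begin{equation}\label{cover}
\textstyle\prod_i GL_{n_i}\times Z(M_\theta)\longrightarrow M_\theta
\end{equation}
whose kernel is a split torus. It is surjective on rational, local and adelic points. We use it to apply results on $GL_n$ to $M_\theta$.

\subsection{Exponents}
Let $H$ be a reductive group over a local field, with root system $\Phi_H\subset\Phi$. Let $\pi$ be an irreducible representation with unitary central character. We write $x(\pi)\in\R\Phi_H$ for the real part of its Langlands datum. We recall two facts \cite[Chapters IV and XI]{BW}.
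\begin{itemize}
\item[(E1)] In a standard module, every constituent other than the Langlands quotient has an exponent of strictly smaller norm.
\item[(E2)] If $\pi$ is unitary, then $\|x(\pi)\|\le\|\rho_{\Phi_H}\|$. If $H$ is split and $\Phi_H$ is irreducible, equality forces $\dim\pi=1$, by the Howe--Moore theorem.
\end{itemize}

\begin{lemma}\label{Aq}
Let $\pi$ be an irreducible unitary representation of $H(\R)$ whose infinitesimal character is regular and integral on the derived algebra. Then, on the derived algebra, $\pi$ is a sum of modules $A_\q(\lambda)$. Let $L$ be the Levi subgroup of $\q$ and $L_0$ its anisotropic kernel. Then
$$\|x(\pi)\|^2=\|\rho_L\|^2-\|\rho_{L_0}\|^2,$$
and the associated variety of ${\rm Ann}(\pi)$ lies in the closure of the Richardson orbit of $\q$.
\end{lemma}
\begin{proof}
The first assertion is the theorem of Salamanca-Riba \cite{SR}. By \cite[Theorem 6.16]{VZ}, $x(\pi)$ is conjugate to the exponent of the trivial representation of $L$. This gives the norm. For the last assertion see \cite{BB}.
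\end{proof}

For $E_{6(2)}$ and $E_{6(-14)}$, and for $\mathfrak{so}(6,6)$, $\mathfrak{so}(8,4)$, $\mathfrak{so}^*(12)$ and $\mathfrak{so}(10,2)$, we find
\begin{equation}\label{types}
\|x(\pi)\|^2\in\{78,73\}\ \text{ in type }E_6,\qquad \|x(\pi)\|^2\in\{55,54,\tfrac{107}2,41\}\ \text{ in type }D_6 .
\end{equation}

\section{Degenerate Whittaker models}

We identify a reductive Lie algebra with its dual. A representation $\pi$ of a real or $p$-adic group \emph{admits} a nilpotent element $e$ if the degenerate Whittaker quotient $\pi_{S,e}$ of \cite{GGS2} is non-zero for some Whittaker pair $(S,e)$. Let $\cO(\pi)$ be the associated variety of ${\rm Ann}(\pi)$ in the real case, and the Zariski closure of the wave front set in the $p$-adic case. We only need odd $p$. We use the following facts.
\begin{itemize}
\item[(W1)] If $\pi$ admits $e$, then the quotient for a neutral pair of $e$ is non-zero \cite[Theorem A]{GGS1}, and $e\in\cO(\pi)$ \cite{MW1,Mat}.
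\item[(W2)] If a $p$-adic $\pi$ is a subquotient of a representation induced from a character of a parabolic subgroup, then $\cO(\pi)$ lies in the closure of the Richardson orbit \cite{MW1}.
\item[(W3)] If $\pi$ maps onto a representation $\sigma$ of $P_\theta/N_\theta$ and $\sigma$ admits $e$, then $\pi$ admits $e$. To see this, add to $S$ a large dominant element of the center of $\mathfrak m_\theta$. In the $p$-adic case, by exactness, $\sigma$ may be any subquotient of $r_\theta(\pi)$.
\item[(W4)] A cuspidal automorphic representation has a non-zero Fourier coefficient attached to an $F$-distinguished nilpotent element $e$, that is, one which lies in no proper Levi subalgebra of an $F$-parabolic \cite[Section 8]{GGS2}. Its local components then admit $e$.
\end{itemize}
The Richardson orbits of the Siegel and Heisenberg parabolic subgroups are $(3A_1)''$ and $A_2$. Their closures are \cite{Car}
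$$\cO_S=\{0,\ A_1,\ 2A_1,\ (3A_1)''\},\qquad \cO_Q=\{0,\ A_1,\ 2A_1,\ (3A_1)',\ A_2\}.$$
The only set of simple roots of type $(3A_1)''$ is $\theta_0$.

\subsection{The non-archimedean case}
For real Satake parameters, the next lemma is closely related to the computation of wave front sets in \cite{CMO}. We give a direct proof, in the spirit of the Kazhdan--Lusztig classification.

\begin{lemma}\label{spherical}
Let $\pi$ be an irreducible spherical representation of $G(F_w)$ with Satake parameter $t$, and put $q=q_w$. Suppose that $r_{\theta_0}(\pi)$ has no generic constituent. Then $t$ is conjugate to $zy^\beta q^{\rho_\beta}$ with $z$ central and $y\in\C^\times$. Hence $\pi$ is a subquotient of a representation induced from a character of $Q$.
\end{lemma}
\begin{proof}
Put $\hat\g_q=\{e\in\hat\g:{\rm Ad}(t)e=qe\}$. Its elements are nilpotent. The Richardson orbit of the dual parabolic subgroup $\hat R$ is the orbit $E_6$.

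Suppose first that some $e\in\hat\g_q$ lies outside the closure of this orbit. Then $e$ has type $D_6$, $E_7(a_3)$, $E_7(a_2)$, $E_7(a_1)$ or $E_7$. Write $t=sq^{H/2}$, where $(e,H,f)$ is an $\mathfrak{sl}_2$-triple centralized by $s$. In the five cases $H/2$ is conjugate to $\rho_\beta+\frac n2\beta$ with $n=0,1,7,11,17$. The centralizer of the triple is respectively $Z\times SL_2$, $Z\times\{\pm1\}$, $Z$, $Z$, $Z$, where $Z=Z(\hat G)$ and $SL_2$ belongs to $\beta$ \cite{Car}. So $t$ has the required form.

Suppose now that $\hat\g_q$ lies in the closure. We derive a contradiction. For $e\in\hat\g_q$, the conjugates of $\hat R$ whose nilradical contains $e$ form a non-empty projective variety, on which $t$ has a fixed point. Inside this parabolic subgroup we can choose a Borel subgroup containing $t$ for which the simple roots $\beta_2,\beta_5,\beta_7$ do not take the value $q$ on $t$. The centralizer $C$ of $t$ is connected, and it has finitely many orbits on the Borel subgroups containing $t$. After conjugation we may therefore assume that
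$$t\in\hat T,\qquad \beta_i(t)\ne q\ \ (i=2,5,7),\qquad C\cdot(\hat{\mathfrak n}\cap\hat\g_q)\text{ is dense in }\hat\g_q,$$
where $\hat{\mathfrak n}$ is the nilradical of the standard Borel subalgebra.

On the flag variety $\mathcal B$ of $C$, consider the homogeneous vector bundle with fiber $\hat\g_q/(\hat{\mathfrak n}\cap\hat\g_q)$. It is generated by the sections in $\hat\g_q$, and a general one of them has a zero. Hence its top Chern class is non-zero. Up to sign this class is
$$E=\prod_{\alpha>0,\ \alpha(t)=q^{-1}}\alpha\ \in H^*(\mathcal B).$$
By Macdonald's formula, the spherical function of $\pi$ at $\mu(\varpi)$, for $\mu$ dominant, is a non-zero constant times the value at $t'=t$ of
$$q^{-\langle\rho,\mu\rangle}\sum_{w'\in W}c(w't')\,\mu(w't'),\qquad c(t')=\prod_{\alpha>0}\frac{1-q^{-1}\alpha(t')^{-1}}{1-\alpha(t')^{-1}} .$$
We have $c(te^X)=U(X)E(X)/\prod_{\alpha>0,\,\alpha(t)=1}\alpha(X)$ with $U(0)\ne0$. By the localization formula, the terms with $w't=t$ add up to $\pm\mu(t)\int_{\mathcal B}UEe^{\mu}$. The ring $H^*(\mathcal B)$ is generated in degree two and satisfies Poincar\'e duality. So this integral is a non-zero polynomial in $\mu$.

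By Casselman's description of the asymptotics of matrix coefficients, the character $\mu(\varpi)\mapsto\mu(t)$ occurs in $r_\emptyset(\pi)$. It comes from some constituent of $r_{\theta_0}(\pi)$. If the $GL_2$-factor of this constituent at $\beta_i$ were one-dimensional, we would have $\beta_i(t)=q$. So the constituent is generic, contrary to the hypothesis.
\end{proof}

\subsection{The global case}
From now on, a discrete representation $\pi$ of the split group $G(\A)$ is always chosen inside one summand of the decomposition by cuspidal support \cite{MW3}. A \emph{datum} of $\pi$ is a pair $(\theta,\sigma)$, where $\sigma$ is a cuspidal representation of $M_\theta(\A)$, not necessarily unitary, which occurs in the normalized constant term of $\pi$ along $P_\theta$. Then $\pi$ embeds in $\Ind_{P_\theta}^G\sigma$. Any two data of $\pi$ are associate.

\begin{lemma}\label{rankone}
Let $(\theta,\sigma)$ be a datum of $\pi$, and let $\Sigma=\theta\cup\{\alpha\}$ with $\alpha\notin\theta$. Assume that all components of $\Sigma$ are of type $A$. Then one of the following holds.
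\begin{enumerate}
\item[(a)] The constant terms of $\pi$ along $P_\Sigma$ are square integrable on $M_\Sigma(F)\backslash M_\Sigma(\A)^1$. In this case $\alpha$ joins two blocks of the same size.
\item[(b)] At every real or finite place $u$, $\pi_u$ admits a regular nilpotent element of $\mathfrak m_\Sigma$. Moreover there is a datum $(\theta',\sigma')$ with $\theta'\subset\Sigma$ such that $r_\Sigma(\pi_u)$ contains the generic constituent of $\Ind^{M_\Sigma}\sigma'_u$ for all finite $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
A datum $(\theta',\sigma')$ with $\theta'\subset\Sigma$ has corank one in $\Sigma$. On the factor $GL_a\times GL_b\subset GL_{a+b}$ where $M_{\theta'}$ and $M_\Sigma$ differ, it has the form $\tau_1|\det|^{s_1}\boxtimes\tau_2|\det|^{s_2}$, with $\tau_i$ unitary and $s_i$ real. If $s_1<s_2$ for all such data, Langlands' criterion \cite[I.4.11]{MW3} gives the square integrability in (a). Then $a=b$, by the description of the residual spectrum of $GL_n$ \cite{MW2}.

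Suppose that $s_1\ge s_2$ for some datum. The local components of $\tau_i$ are induced from essentially square integrable representations with exponents in $(-\frac12,\frac12)$. Two such representations induce irreducibly, and so commute, when their exponents differ by less than $1$. Hence $I_u=\Ind^{M_\Sigma}\sigma'_u$ is isomorphic to a standard module. It therefore embeds in its Whittaker model \cite{JS2,J2}, so all its non-zero subrepresentations are generic. Frobenius reciprocity gives a non-zero map from $\pi_u$ to $I_u$, and (b) follows from (W3).
\end{proof}

\begin{lemma}\label{support}
Let $(\theta,\sigma)$ be a datum of $\pi$, and let $v$ be a real or odd finite place.
\begin{enumerate}
\item If $\cO(\pi_v)\subset\cO_S$, then $\theta=\emptyset$ or $\theta=\theta_0$.
\item If $\cO(\pi_v)\subset\cO_Q$, then $\theta$ is empty, of type $A_1$, or of type $D_4$. In the last case the local components of $\sigma$ admit an element of type $A_2$.
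\end{enumerate}
\end{lemma}
\begin{proof}
By (W4), the local components of $\sigma$ admit an $F$-distinguished element $e\in\mathfrak m_\theta(F)$. By (W3) and (W1), $e\in\cO(\pi_v)$. The minimal $F$-Levi subalgebras containing $e$ are all conjugate, because they are the centralizers of the maximal split tori which fix $e$. We find one of them.

After conjugation by $G(F)$, $e$ lies in the piece $\g_2$ of the grading given by its weighted Dynkin diagram. For the types $A_1$, $2A_1$ and $(3A_1)''$ we have $\g_2\subset\mathfrak J$, and every element of $\mathfrak J(F)$ can be diagonalized. For $(3A_1)'$ we have $\g_2=\wedge^2F^6$, and we choose a symplectic basis. In these cases $e$ is conjugate to a sum of root vectors for orthogonal roots. For $A_2$, the space $\g_2$ is a half-spin representation of $Spin_{12}$. In Freudenthal coordinates $e$ is conjugate to $(1,0,\mathrm{diag}(a,b,c),a')$, which lies in a split Levi subalgebra of type $D_4$. For these normal forms see \cite{Ig,Kr}.

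An $F$-distinguished element in split type $A$ is regular. So there are three possibilities: $\theta$ consists of orthogonal roots and has the type of $e$; or $e$ and $\theta$ both have type $A_2$; or $e$ has type $A_2$ and $\theta$ has type $D_4$.

Let $\theta$ consist of orthogonal roots, and suppose that no simple root is adjacent to exactly one element of $\theta$. Looking at the end nodes, we get $\beta_3,\beta_4,\beta_6\notin\theta$. Looking at $\beta_3,\beta_4,\beta_6$, we then get $\theta=\emptyset$ or $\theta=\theta_0$. So for every other orthogonal set $\theta$ there is an $\alpha$ which joins blocks of sizes $2$ and $1$. Then (b) of Lemma \ref{rankone} holds, and $\cO(\pi_v)$ contains the orbit $A_2+(|\theta|-1)A_1$. This is impossible in case (1), and forces $|\theta|=1$ in case (2).

If $\theta$ has type $A_2$, an adjacent root joins blocks of sizes $3$ and $1$. Then $\cO(\pi_v)$ contains the orbit $A_3$, which is impossible. Finally, $\theta_0$ does not occur in case (2), because $(3A_1)''\not\subset\cO_Q$.
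\end{proof}

\begin{lemma}\label{borel}
Suppose that $\pi$ has a datum $(\emptyset,\sigma)$ and has regular integral infinitesimal character at a real place. Then $\dim\pi=1$.
\end{lemma}
\begin{proof}
The real part of the Hecke character $\sigma$ is the real part of that infinitesimal character, so its norm is at least $\|\rho\|$. It is also conjugate to $x(\pi_w)$ at every unramified place $w$. By (E2), $\dim\pi_w=1$. Strong approximation gives $\dim \pi=1$.
\end{proof}

\section{Automorphic forms on the split group}

\subsection{The Ikeda type lift as a residue}\label{residue}
Put $M=M_{\theta_0}$. The non-trivial central element of $E_7^{\rm sc}(\C)$ is $(-1)^h$. Hence the normal subgroup $Z(\hat G)\cdot SL_2^3$ of $\hat M$ is the group of triples in $GL_2(\C)^3$ with equal determinants. Dually, there is an exact sequence
$$1\longrightarrow A\longrightarrow M\longrightarrow GL_2^3/\{(a,b,c)\in\mathbb G_m^3:abc=1\}\longrightarrow1,$$
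where $A$ is the split torus whose cocharacter lattice has basis
\begin{equation}\label{basis}
\beta_1,\quad\beta_3,\quad\beta_2+2\beta_4+\beta_5,\quad\beta_5+2\beta_6+\beta_7 .
\end{equation}
Thus $\sigma(\tau)=\tau\boxtimes\tau\boxtimes\tau$ is a cuspidal representation of $M(\A)$. It occurs with multiplicity one.

The weight $\Lambda+ah$ is strictly dominant for $0<a<\frac12$. So $\Ind_R^G(\sigma(\tau_u)\otimes\Lambda)$ is a standard module even when $\tau_u$ is not tempered. Its Langlands quotient $\Ik(\tau_u)$ is the socle of $\Ind_R^G(\sigma(\tau_u)\otimes(-\Lambda))$. At a real place its infinitesimal character is $\Lambda+s_uh$.

If $\tau_w$ has Satake parameter $\{zy,zy^{-1}\}$, then $\Ik(\tau_w)$ has Satake parameter $zy^hq^\Lambda$. It is therefore a subquotient of a representation induced from a character of the Siegel parabolic subgroup. By (W2) and \eqref{casimir},
\begin{equation}\label{unram}
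\cO(\Ik(\tau_w))\subset\cO_S,\qquad 78\le\|x(\Ik(\tau_w))\|^2<80 .
\end{equation}
The two largest eigenvalues of this parameter in the representation of dimension $56$ are $zy^{\pm1}q^8$. So $\Ik(\tau_w)$ determines $\tau_w$.

\begin{prop}\label{exist}
The representation $\Ik(\tau)$ occurs in the residual spectrum of $G$.
\end{prop}
\begin{proof}
We follow Jacquet's construction of Speh representations \cite{J1}. The restrictions of the roots to $\theta_0^\perp$ form a system of type $F_4$. A long root $\gamma$ has multiplicity one, and its $L$-function is $L_\gamma=\zeta_F$. A short root carries the tensor product of the standard representations of two of the factors $SL_2$, and $L_\gamma(s)=L(s,\tau\times\tau^\vee)$. The number $(\Lambda,\gamma)$ is the height of $\gamma$.

The constant term along $R$ of the Eisenstein series $E(f,\lambda)$ attached to $\sigma(\tau)$ is $\sum_{w'\in W(F_4)}M(w',\lambda)f$. Let $V$ be a large finite set of places. The term for $w'$ is the product of the local intertwining operators at $V$ and of
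$$\prod_{\gamma>0,\ w'\gamma<0}\frac{L^V_\gamma((\lambda,\gamma))}{L^V_\gamma((\lambda,\gamma)+1)} .$$
The local operators converge near $\lambda=\Lambda$. The functions $L^V_\gamma(s)$ have a simple pole at $s=1$, and are finite and non-zero for $s>1$ \cite{JS1}. Multiply by $\prod_{i=1,3,4,6}((\lambda,\beta_i)-1)$ and let $\lambda\to\Lambda$. Only the longest element survives, and its image is $\otimes_u\Ik(\tau_u)$. The singularities of $E(f,\lambda)$ are those of its constant term, so we obtain a space of automorphic forms isomorphic to $\Ik(\tau)$. Its only cuspidal exponent is $-\Lambda$, so it is square integrable.
\end{proof}

\subsection{The orbit $(3A_1)''$}

\begin{prop}\label{siegel}
Let $\pi$ be a discrete representation of $G(\A)$ whose cuspidal support is not on the Borel subgroup. Suppose that $\cO(\pi_v)\subset\cO_S$ at one real or odd finite place. Then $\pi$ is the space constructed in Proposition \ref{exist}, for some $\tau$.
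\end{prop}
\begin{proof}
By Lemma \ref{support}, every datum has the form $(\theta_0,\sigma)$. For $\alpha\notin\theta_0$, the set $\Sigma=\theta_0\cup\{\alpha\}$ has type $4A_1$ or $A_3+A_1$, and its regular nilpotent elements are not in $\cO_S$. So (a) of Lemma \ref{rankone} holds for all four choices of $\alpha$. We apply \cite{MW2} to the constant terms along $P_\Sigma$.

For $\alpha=\beta_1,\beta_3$, they are invariant under the group $SL_2(\A)$ attached to $\alpha$. So the cocharacter $\alpha$ acts on the normalized constant term along $R$ by $|a|^{-1}$. For $\alpha=\beta_4,\beta_6$, they lie in sums of Speh representations of $GL_4$. The normalized constant term of a Speh representation is $\tau'|\det|^{-1/2}\boxtimes\tau'|\det|^{1/2}$, on which $\mathrm{diag}(a,a,a^{-1},a^{-1})$ acts by $|a|^{-2}$.

These are the four cocharacters \eqref{basis}. Hence $A(\A)$ acts on the normalized constant term along $R$ by the character $-\Lambda$, and
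$$\sigma=(\tau_2\boxtimes\tau_5\boxtimes\tau_7)\otimes(-\Lambda),$$
where the $\tau_i$ are unitary cuspidal with a common central character.

For $\alpha=\beta_4$, consider the partial $L$-function of $\tau_2\boxtimes\tau_5\boxtimes\tau_7$ attached to the nilradical of $\hat R\cap\hat M_\Sigma$. It equals $L^V(s,\tau_2\times\tau_5^\vee)$. Computed through \eqref{cover}, it also equals $L^V(s,\tau'\times\tau'^\vee)$. It thus has a pole at $s=1$, and $\tau_2\simeq\tau_5$. In the same way $\tau_5\simeq\tau_7$. Call this representation $\tau$.

The constant term along $R$ now maps $\pi$ onto the socle of $\Ind_R^G(\sigma(\tau)\otimes(-\Lambda))$. It does the same to the space of Proposition \ref{exist}. An automorphic form with this cuspidal support is determined by its constant term along $R$. So the two spaces coincide.
\end{proof}

\subsection{The orbit $A_2$}

\begin{prop}\label{heis}
Let $\pi$ be a discrete representation of $G(\A)$ whose cuspidal support is not on the Borel subgroup. Suppose that, at a real place $v$, its infinitesimal character is regular and $\cO(\pi_v)\subset\cO_Q$. Then $\pi$ is a Heisenberg lift of some $(\chi,\tau)$, with infinitesimal character $\rho_\beta+s_u\beta$ at each real place $u$.
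\end{prop}
\begin{proof}
Below, $w$ runs over the finite places outside a large finite set, and $q=q_w$.

\emph{Step 1: the local components.} We use Howe's argument for singular forms \cite{Ho}. A non-degenerate character of $N$ belongs to the orbit $(3A_1)''$. By (W1) at $v$, all non-degenerate Fourier coefficients of $\pi$ along $N$ vanish.

Suppose that $\xi\in\pi_w$ has non-zero image in the twisted Jacquet module for a non-degenerate character $\psi$ of $N(F_w)$. Choose a compact open neighborhood of $\psi$ consisting of non-degenerate characters. Let $\varphi\in C_c^\infty(N(F_w))$ have its characteristic function as Fourier transform. Then $\pi_w(\varphi)\xi\neq0$. But all Fourier coefficients of a form with this component at $w$ vanish, a contradiction.

By (W1) and (W3), $r_{\theta_0}(\pi_w)$ therefore has no generic constituent, and Lemma \ref{spherical} applies to $\pi_w$.

\emph{Step 2: the cuspidal datum.} Let $(\theta,\sigma)$ be a datum. By Lemma \ref{support}, $\theta$ has type $D_4$ or $A_1$. In the first case put $\Sigma=\theta$, and let $\beta$ be its highest root. In the second case enlarge $\theta$ to a set $\Sigma$ of type $A_2$. Then (b) of Lemma \ref{rankone} holds. We replace $(\theta,\sigma)$ by the datum given there, and write $\theta=\{\beta\}$. In both cases $r_\Sigma(\pi_w)$ has a constituent which admits an element of type $A_2$ and has the supercuspidal support of $\sigma_w$.

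Apply the geometric lemma to $r_\Sigma$ of a representation induced from a character of $Q$. The pieces are indexed by the $\Sigma$-dominant roots $\gamma\in\Phi$. The piece for $\gamma$ is induced from a character of the parabolic subgroup of $M_\Sigma$ whose Levi subgroup has the roots orthogonal to $\gamma$, and its parameter is $zy^\gamma q^{\rho_\gamma}$. If $\gamma$ is not a root of $M_\Sigma$, then it restricts to zero or to a minuscule weight of $M_\Sigma$. By (W2), such a piece admits only elements of type $0$, $A_1$ or $2A_1$. So our constituent lies in the piece indexed by the roots of $M_\Sigma$. It follows that the Satake parameter of $\sigma_w$ is conjugate \emph{in $\hat M_\Sigma$} to
\begin{equation}\label{param}
z_w\,y_w^\beta\,q^{\rho_\beta}.
\end{equation}

The representation of $\hat G$ of dimension $56$ has a weight $\mu$ orthogonal to $\Sigma$. It is a central cocharacter of $M_\Sigma$. The central character of $\sigma$ takes the value $z_wq^{(\mu,\rho_\beta)}$ at $\mu(\varpi_w)$. Hence $z_w=\chi(\varpi_w)$ for a Hecke character $\chi$. It is unitary, since $\chi^2$ is the central character of $\pi$. After twisting $\pi$ we may assume that $z_w=1$. Then $Z(M_\Sigma)(\A)$ acts on $\sigma$ through $-\rho_\beta$. It remains to show that the $\{y_w^{\pm1}\}$ are the parameters of a cuspidal representation.

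\emph{Step 3: $\theta$ of type $A_1$.} Pull $\sigma$ back to $GL_2\times GL_1\subset GL_3$. After a twist by a real power of $|\det|$ we get $\tau\boxtimes\eta$, with $\tau$ cuspidal, such that $\tau\boxplus\eta$ has Satake parameters $\{y_w,y_w^{-1},q^j\}$. Here $\pm j$ is the value of $\rho_\beta$ on the other element of $\Sigma$, so $j\in\frac12+\Z$.

If $\eta(\varpi_w)\neq q^j$ for all $w$, then $\tau$ has the parameters $\{q^j,\eta(\varpi_w)^{-1}\}$ of a sum of two Hecke characters. This contradicts cuspidality \cite{JS1}. So $\eta(\varpi_w)=q^j$ for one $w$, and $\tau$ is unitary. Its local exponents then lie in $(-\frac12,\frac12)$, so $q^j$ is never an eigenvalue of $\tau_w$. Thus $\tau_w$ has parameter $\{y_w^{\pm1}\}$ for all $w$, and $\sigma=\tau\otimes(-\rho_\beta)$. This also gives the infinitesimal character, since $-1\in W(D_6)$.

\emph{Step 4: $\theta$ of type $D_4$.} Up to a positive character, $\sigma$ is a cuspidal representation of $M_\theta/Z(M_\theta)=PGSO_8$. By \eqref{param}, its Satake parameter is $y_w^\beta q^{(\beta_2+\beta_3+\beta_5)/2}$. A constituent of its pull-back to $SO_8$ has parameter
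\begin{equation}\label{eight}
\{q,\ 1,\ 1,\ q^{-1}\}\cup\{y_w^{\pm1}q^{\pm1/2}\}.
\end{equation}
By \cite[Theorem 1.5.2]{A3}, these are the Satake parameters of a sum $\psi=\boxplus_i\tau_i[d_i]$ with matching infinitesimal characters. The $\tau_i$ are self-dual and cuspidal, and $\tau_i$ is symplectic when $d_i$ is even. The exponents of $\tau_{i,w}$ lie in $(-\frac12,\frac12)$ and are symmetric about $0$. The exponents of \eqref{eight} are $\pm1,0,0,\pm\frac12\pm a$, for some $a=a_w\ge0$.

Suppose that all $d_i$ are odd. At least two exponents are $\ge\frac12$. So the partition of $8$ given by the Arthur $SL_2$ is one of the following.
\begin{itemize}
\item $(7,1)$. By (E2), $\sigma_w$ is a character, and it does not admit an element of type $A_2$.
\item $(5,3)$. The infinitesimal character is $(2,1,1,0)$, which is singular.
\item $(5,1,1,1)$. The exponents $\geq\frac12$ are exactly $2$ and $1$. So $a=\frac32$, and $a-\frac12$ is a third such exponent.
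\item $(3,3,1,1)$. Write $\psi=\tau'[3]\boxplus\tau''$ with $\tau',\tau''$ isobaric on $GL_2$. The exponents $\ge\frac12$ have the form $1\pm b$. So $b=0$ and $a=\frac12$ at every $w$. Write $y_w^{\pm1}=\zeta q^{1/2}$ with $|\zeta|=1$. Then $\tau'_w$ has parameter $\{1,\zeta\}$ and $\tau''_w$ has parameter $\{1,\zeta^{-1}\}$. Hence $\tau''\simeq\tau'^\vee\simeq\tau'$, and the infinitesimal character of $\psi$ is singular.
\end{itemize}
Each case is contradictory, so some $d_i$ is even.

A summand with $d_i$ even has dimension at least $4$ and has no integral exponent. By \eqref{eight}, there is exactly one such summand. It is $\tau[2]$ with $\tau$ cuspidal on $PGL_2$, and its parameter is $\{y_w^{\pm1}q^{\pm1/2}\}$. So $\tau_w$ has parameter $\{y_w^{\pm1}\}$, and $\psi=\tau[2]\boxplus1[3]\boxplus1$. At a real place $u$ its infinitesimal character is $(s_u+\frac12,s_u-\frac12,1,0)$. Together with the central character of $\sigma$, this gives $\rho_\beta+s_u\beta$ for $\pi_u$.
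\end{proof}

\section{Transfer to the split group}

Let $\mathcal E$ be the family of quasi-split groups obtained from $G$ by repeatedly passing to elliptic endoscopic groups; it includes $G$. When a $z$-extension is needed we take one, with unitary central character and with an $L$-embedding that is bounded on the Weil group. The root system of each $H\in\mathcal E$ is a subsystem of $\Phi$, and the $L$-embeddings preserve the norms of exponents.

\begin{lemma}\label{family}
Let $H\in\mathcal E$ and $H\ne G$. Then $\|\rho_{\Phi_H}\|^2\le111/2$. If $\Phi_H$ contains $D_6$, then $H$ is the split group $H_0$ with $\hat H_0=Z(\hat G)\cdot Spin_{12}\cdot SL_2$.
\end{lemma}
\begin{proof}
Centralizers of semisimple elements in $\hat G$ are connected. So the proper elliptic endoscopic groups of $G$ are split of semisimple rank $7$. Their types are $D_6+A_1$, $A_7$, $A_5+A_2$ and $2A_3+A_1$. The bound follows from \eqref{norms}.

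A semisimple element of $\hat H_0$ which commutes with $Spin_{12}$ lies in $Z(\hat G)\times SL_2$. Its centralizer in $\hat H_0$ is $\hat H_0$ or a Levi subgroup. So it defines no proper elliptic endoscopic datum.
\end{proof}

\subsection{The archimedean case}

\begin{lemma}\label{real}
Let $\Theta$ be a stable virtual character of a real endoscopic group, all of whose irreducible constituents satisfy $\|x\|<b$. Then the same bound holds for the constituents of its transfer. This includes transfer from the quasi-split inner form.
\end{lemma}
\begin{proof}
By (E1), the irreducible characters with $\|x\|<b$ span the same space as the standard characters with $\|x\|<b$. A stable virtual character is a combination of the stable sums of standard characters attached to Langlands parameters \cite[Lemma 18.11]{ABV}. Standard characters are linearly independent, so only parameters with $\|x\|<b$ occur in $\Theta$. By Shelstad's identities \cite{Sh} and parabolic induction, each such sum transfers to a combination of standard characters attached to the composed parameter. Their exponents have the same norm.
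\end{proof}

\subsection{The global case}
Fix a large finite set $V$ of places, a family $c$ of Satake parameters outside $V$, and an infinitesimal character $\nu$ which is regular at a real place $v$. Let $I^{G'}_{\nu,c}$ be the character of $G'(F_V)$ on the vectors, unramified outside $V$, in the part of the discrete spectrum with invariants $(\nu,c)$. This is the whole $(\nu,c)$-part of Arthur's distribution $I_{\rm disc}$. Indeed, the other terms are induced from representations fixed by a non-trivial Weyl element, so they have singular infinitesimal character at $v$.

The stabilization of the trace formula (\cite{A2}, \cite[Section 3.3]{A3}, \cite[X.8.1]{MW4}) states that
\begin{equation}\label{stab}
I^{G'}_{\nu,c}(f')=S^G_{\nu,c}(f)+\sum_{H\ne G}\iota(G,H)\sum_{(\nu_H,c_H)\mapsto(\nu,c)}S^H_{\nu_H,c_H}(f^H).
\end{equation}
Here $H$ runs over the elliptic endoscopic data, $f$ and $f^H$ are transfers of $f'$, the sums are finite, and the distributions $S$ are stable. The same formula holds with $G'$ replaced by any $H\in\mathcal E$, and it defines $S^H$ inductively. When the test function away from $v$ is fixed, each term is a virtual character at $v$.

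\begin{lemma}\label{descent}
Let $H\in\mathcal E$ and $b\ge0$. Suppose that, for some test function away from $v$, the virtual character $S^H_{\nu_H,c_H}$ has a constituent with $\|x\|\ge b$. Then there are a group $H_1$, equal to $H$ or an iterated endoscopic group of $H$, and a discrete representation $\pi_1$ of $H_1(\A)$, such that the invariants of $\pi_1$ map to $(\nu_H,c_H)$ and $\|x(\pi_{1,v})\|\ge b$.
\end{lemma}
\begin{proof}
By \eqref{stab} for $H$, the constituent occurs in $I^H_{\nu_H,c_H}$ or in the transfer of a term from a proper endoscopic group. In the first case take $H_1=H$. In the second case, Lemma \ref{real} shows that this term satisfies the hypothesis. We conclude by induction on the number of roots.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{main3}}
Let $(\nu,c)$ be the invariants of $\Ik(\tau)$. Then $\nu$ is regular and integral at $v$.

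Suppose that $S^H_{\nu_H,c_H}\ne0$ for a term with $H\ne G$ in \eqref{stab}. Lemma \ref{descent} with $b=0$ gives a unitary representation of some $H_1\neq G$ whose Satake parameters map to $c$. By (E2) and Lemma \ref{family}, their exponents have square norm at most $111/2$. This contradicts \eqref{unram}. Applying \eqref{stab} to both $G'$ and $G$, we obtain
$$I^{G'}_{\nu,c}(f')=S^G_{\nu,c}(f)=I^G_{\nu,c}(f).$$

Let $\pi$ contribute to $I^G_{\nu,c}$. By \eqref{unram}, it is not one-dimensional, and $\cO(\pi_w)\subset\cO_S$ for $w\notin V$. By Lemma \ref{borel} and Proposition \ref{siegel}, it is the residual representation attached to some $\tau'$. Since $c$ determines $\tau$, we have $\tau'=\tau$. With Proposition \ref{exist}, this gives
$$I^G_{\nu,c}=\prod_{u\in V}\Theta_u .$$
This distribution is stable, so each factor is stable. The Kottwitz signs have product $1$, so $I^{G'}_{\nu,c}=\prod_{u\in V}\Theta'_u$. As $V$ is arbitrarily large, this is the asserted formula for $L^2_\tau(G')$.

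We prove (1). The representation $\Ik(\tau_u)$ is unitary by Proposition \ref{exist}. Its infinitesimal character is regular and integral, and $\|x\|^2=78$. By Lemma \ref{Aq} and \eqref{norms}, it is of type $E_6$.

Fix a Cartan subgroup which is compact modulo the center. The parabolic subalgebras of type $E_6$ containing it correspond to the $56$ minuscule weights. For the split group these form two orbits of size $28$ under the Weyl group of $SU(8)$. The non-identity component of $G(\R)$ exchanges the two orbits. Hence the Adams--Johnson packet of $G(\R)$ has one member, induced from the identity component, and this member is $\Ik(\tau_u)$.

By \cite{AJ} (see also \cite[Section 3.2]{Ta}), its transfer to $G'(\R)$, multiplied by the Kottwitz sign, is
$$\sum(-1)^{q(L^*)-q(L)}\,\Theta_{A_\q(\lambda)} .$$
The sum is over the packet of $G'(\R)$, $L^*$ is the quasi-split form of $L$, and $2q(L)$ is the dimension of the symmetric space of the derived group of $L$. That group is $E_{6(2)}$, $E_{6(-14)}$ or compact. So $q(L)$ is $20$, $16$ or $0$, and all the signs are $+1$.

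We prove (2). We may assume that $G'_u$ is not split. Its anisotropic kernel is then $\theta_0$, so the elliptic elements of $M(F_u)$ transfer to $G'(F_u)$. The triple $(R,\sigma(\tau_u),\Lambda)$ is the Langlands datum of $\Ik(\tau_u)$. Hence the part of $r_{\theta_0}(\Ik(\tau_u))$ with central exponent $-\Lambda$ is exactly $\sigma(\tau_u)\otimes(-\Lambda)$. Its character is non-zero at some regular elliptic $m$. By Casselman's formula \cite{Cas} and the linear independence of characters of $A(F_u)$, we have $\Theta_u(ma)\ne0$ for some sufficiently contracting $a\in A(F_u)$. So $\Theta'_u\neq0$. \qed

\subsection{Proof of Theorem \ref{main2}}
Let $(\nu,c)$ be the invariants of $\pi$, and put $b=\|x(\pi_v)\|$. By \eqref{types}, $b^2\ge41$, and $b^2\ge73$ in case (1). Choose a test function away from $v$ for which $\pi_v$ occurs in $I^{G'}_{\nu,c}$. By \eqref{stab} and Lemmas \ref{real} and \ref{descent}, there are $H\in\mathcal E$ and a discrete representation $\pi_1$ of $H(\A)$ whose invariants map to $(\nu,c)$, with $\|x(\pi_{1,v})\|\ge b$. By Lemma \ref{Aq}, $\pi_{1,v}$ contains some $A_\q(\lambda)$ with $\|\rho_L\|\ge b$.

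If $H=G$, then $\pi_1$ is not one-dimensional. Otherwise almost all $\pi_w$ would be characters, and so would $\pi$, by strong approximation.

Suppose that $L$ has semisimple rank $7$. Then $L=H$ and $\nu_v=\rho_{\Phi_H}$. Since $\|\nu_v\|\ge\|\rho\|$, we get $H=G$. Strong approximation then makes $\pi_1$ one-dimensional, which we have excluded. So by \eqref{norms}, $L$ has type $E_6$ or $D_6$, and it has type $E_6$ in case (1).

Let $L$ have type $E_6$. Then $H=G$ by Lemma \ref{family}, and $\cO(\pi_{1,v})\subset\cO_S$ by Lemma \ref{Aq}. Lemma \ref{borel} and Proposition \ref{siegel} give $\pi_1=\Ik(\tau)$. Since $\Lambda+s_vh$ is regular and integral, $\tau_v$ is a discrete series of weight at least $10$. This proves (1). By Theorem \ref{main3}, $\pi_v$ is now of type $E_6$ or a discrete series. So, by \eqref{types}, this situation does not arise in case (2).

In case (2), therefore, $L$ has type $D_6$, and $H$ is $G$ or $H_0$. If $H=G$, then $\cO(\pi_{1,v})\subset\cO_Q$, and we apply Lemma \ref{borel} and Proposition \ref{heis}.

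If $H=H_0$, then $\pi_{1,v}$ is trivial on $Spin_{12}(F_v)$. By strong approximation, $\pi_1$ is trivial on $Spin_{12}(\A)$. The quotient of $H_0$ by the image of $Spin_{12}$ has dual group $Z(\hat G)\times SL_2$, so it is $\mathbb G_m\times PGL_2$. Since $H_0$ is split, the quotient map is surjective on rational and adelic points. Thus $\pi_1=\chi\boxtimes\tau$, with $\tau$ discrete on $PGL_2$. Its Satake parameters are $\chi(\varpi_w)y_w^\beta q_w^{\rho_\beta}$, and its infinitesimal characters are $\rho_\beta+s_u\beta$.

In both cases, regularity and integrality at $v$ give $|2s_v|\ge17$. So $\tau$ is cuspidal, and $\tau_v$ is a discrete series of weight at least $18$. \qed

\subsection{Proof of Theorem \ref{main1} and Corollary \ref{cor}}
Every real form of $E_7$ has discrete series. By \cite{BoC},
$$H^j_0=\bigoplus_\pi m(\pi)\,\pi_f\otimes H^j(\g,K_\infty;\pi_\infty),$$
where $\pi$ runs over the infinite-dimensional discrete representations and $m(\pi)$ is the multiplicity. If $\pi$ contributes, its infinitesimal character is $\rho$ at all real places. By \cite{VZ}, $\pi_v$ contains a module $A_\q(0)$ with $\q$ proper. The cohomology of this module begins in degree
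$$R(\q)=\tfrac12(\dim\mathfrak p-\dim\mathfrak p_L),$$
where $\mathfrak p$ and $\mathfrak p_L$ are the non-compact parts of the derived algebras. It is one-dimensional in that degree, and it is concentrated in degrees of that parity.

We go through the possible $L$. For type $E_6$, we decompose the $56$ minuscule weights under the Weyl group of $K_\infty$.
\begin{itemize}
\item For $E_{7(-25)}$, the orbits have sizes $27,27,1,1$, with $R(\q)=11,11,27,27$.
\item For $E_{7(-5)}$, they have sizes $32,24$, with $R(\q)=12,16$.
\item For $E_{7(7)}$, they have sizes $28,28$, with $R(\q)=15,15$.
\end{itemize}
So the cohomology of the Adams--Johnson packet has dimension $d$ in degree $r$.

For type $D_6$ we have $\dim\mathfrak p_L\le36$. In $E_{7(-25)}$ the group $L$ is Hermitian, so a non-compact $D_6$ is $\mathfrak{so}^*(12)$ or $\mathfrak{so}(10,2)$, with $R(\q)=12$ or $17$. In every case $R(\q)>r$.

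For the remaining types $\dim\mathfrak p_L\le26$, the value for $\mathfrak{so}(6,4)\oplus\mathfrak{sl}_2(\R)$. If $L$ is Hermitian, then $\dim\mathfrak p_L\le22$ unless its derived algebra is $\mathfrak{su}(4,3)$. This algebra does not occur in $E_{7(-25)}$. Indeed, a subsystem $A_6$ lies in an $A_7$. Counting non-compact roots in $\mathfrak e_7=\mathfrak{sl}_8\oplus\wedge^4\C^8$, we obtain $54$ only when this $A_7$ is $\mathfrak{su}(6,2)$. Thus $R(\q)>r'$ for all the remaining types.

It follows that a representation which contributes in a degree $j\le r'$ is of type $E_6$ or $D_6$ at $v$, and of type $E_6$ if $j=r$. Apply Theorem \ref{main2}. By \eqref{casimir}, at every real place $u$ we have $78+6s_u^2=399/2$ in the first case, and $55+2s_u^2=399/2$ in the second. So $\tau$ has parallel weight $10$ or $18$ respectively. This proves (2).

In degree $r$, only the spaces $L^2_\tau(G')$ with $\tau$ of parallel weight $10$ contribute. At a compact place the Adams--Johnson packet consists of the trivial representation. By Theorem \ref{main3} and the linear independence of characters, $L^2_\tau(G')$ is the tensor product of the sum of the packet at $v$ with a representation $\Ik'(\tau_f)$ of character $\prod_{w<\infty}\Theta'_w$. This gives the isomorphism in (1). There are forms of parallel weight $10$ which are square integrable at all finite places where $G'$ is not split. For these, $\Ik'(\tau_f)\ne0$ by Theorem \ref{main3}(2).

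For the corollary, note that the boundary of the Baily--Borel compactification is empty or has complex codimension at least $17$. In degrees less than $17$, ordinary cohomology therefore equals intersection cohomology. The latter equals $L^2$-cohomology, by Zucker's conjecture as proved by Looijenga and by Saper and Stern. The parity assertion follows from $R(\q)=11$ in type $E_6$ and $R(\q)=12$ in type $D_6$. Finally, let $\mathfrak u$ be the nilradical of $\q$. For the two orbits of size $27$, the pair $(\dim\mathfrak u\cap\mathfrak p^+,\dim\mathfrak u\cap\mathfrak p^-)$ is $(10,1)$ or $(1,10)$. By \cite[Proposition 6.19]{VZ}, these are the Hodge types. \qed

\section{Standard $L$-functions of the cohomology classes}

Let $S_n$ be the irreducible representation of $SL_2(\C)$ of dimension $n$. Under the two maps $SL_2\times SL_2\to\hat G$ which define our lifts, the representation of dimension $56$ becomes respectively
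$$S_4\boxtimes S_1\ \oplus\ S_2\boxtimes(S_{17}\oplus S_9),\qquad S_2\boxtimes(S_{11}\oplus S_1)\ \oplus\ S_1\boxtimes(S_{16}\oplus S_{10}\oplus S_6).$$
Theorem \ref{main2} therefore gives the following.

\begin{corollary}
Let $\pi$ be as in Theorem \ref{main2}, for instance a representation which contributes to $H^j_0$ with $j\le r'$. Up to finitely many Euler factors, $L(s,\pi,{\rm St})$ equals
$$L(s,{\rm Sym}^3\tau\otimes\omega_\tau^{-1})\prod_{i=-8}^8L(s+i,\tau)\prod_{i=-4}^4L(s+i,\tau)$$
in case (1), where $\omega_\tau$ is the central character of $\tau$. In case (2) it equals
$$L(s,\tau\otimes\chi)\prod_{i=-5}^5L(s+i,\tau\otimes\chi)\prod_{n\in\{6,10,16\}}\ \prod_{i=1}^{n}L\big(s+\tfrac{n+1}2-i,\chi\big).$$
In particular, it has a meromorphic continuation and a functional equation.
\end{corollary}

For $\omega_\tau=1$, the first expression is the one found in \cite{KY1,KY2} for the holomorphic lifts.

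\end{document}
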